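# Singularity models of the Ricci flow need not be solitons

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $n\ge5$ we construct Ricci flows on closed manifolds that have a singularity model which is neither a Ricci soliton nor a product of Ricci solitons. The singularities are of Type I and occur at the first singular time. More generally, we realize a class of compact ancient solutions, times a line, as singularity models. We also determine all singularity models of the flows we construct.

## 1. Introduction

Let $G(t)$, $t\in[t_0,0)$, be a Ricci flow on a closed manifold. A *singularity model* of $G$ is a smooth complete pointed limit of the flows
$$\lambda_i\,G(t_i+s/\lambda_i),\qquad s\le0,$$
based at points $p_i$ with $\lambda_i=|\mathrm{Rm}|(p_i,t_i)\to\infty$. The singularity is of *Type I* if $|\mathrm{Rm}|\le C/|t|$.

It is a long-standing expectation that singularity models are self-similar. For instance, Guenther, Isenberg and Knopf [GIK, §2] write: "In any dimension, it is reasonable to expect finite-time singularity models to be shrinking or steady solitons." A product of solitons with different soliton constants is not a soliton, so the question should be asked factor by factor (compare [DDSZ]).

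**Question.** *Is every singularity model of the Ricci flow, after passing to the universal cover, a product of Ricci solitons?*

### Previous results

- In dimension 3 the answer is yes, by work of Hamilton, Perelman and Brendle [Br]; see [CFSZ]. For 3-dimensional flows continued through singularities, Choi and Haslhofer [CH] showed that Perelman's oval is a blow-up limit if and only if spherical singularities accumulate.
- In all dimensions, blow-ups of a Type I flow at a *fixed* singular point are shrinking solitons (Naber [Na], Enders–Müller–Topping [EMT]). Bamler [Ba] removed the Type I assumption, allowing singular limits.
- For collapsing Kähler–Ricci flows on Fano bundles with Kähler–Einstein fibre, Jian and Song [JS] showed that limits at arbitrary moving points are also shrinkers.
- Ancient solutions that are not solitons are abundant. For example, they emerge from unstable compact shrinkers (Kröncke [Kr], Choi–Lai [CL]). But constructions of closed flows with a prescribed model, such as [AIK] and [St], produce solitons.

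To my knowledge, no singularity model violating the Question was known in any dimension.

### New results

**Theorem 1.** *For every $n\ge5$ there is a Ricci flow on a closed $n$-manifold, with a Type I singularity, that has a singularity model $\mathbb R^{n-4}\times(N^4,h(s))$ with $N$ closed and simply connected, no time slice of which is a Ricci soliton or a product of Ricci solitons. In each dimension, a five-parameter family of such models occurs, distinct modulo isometry, scaling and time translation.*

Here solitons may have any sign and need not be gradient.

Theorem 1 follows from a realization theorem. Write
$$\Delta_Lu=\nabla^*\nabla u-2\mathrm{Rm}(u)+\mathrm{Ric}\circ u+u\circ\mathrm{Ric}$$
for the Lichnerowicz Laplacian on symmetric 2-tensors. Call a closed connected manifold $(N,g_N)$ *admissible* if $\mathrm{Ric}=\frac12g_N$ and $\Delta_L\ge0$. Every Kähler–Einstein Fano manifold is admissible after scaling (§2).

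**Theorem 2.** *Let $(N,g_N)$ be admissible and let $\varphi\in\ker\Delta_L$. Let $h(t)$, $t\in(-\infty,0]$, be a smooth Ricci flow on $N$ with*
$$h(t)=|t|g_N+\varphi+\xi(t),\qquad \|\xi(t)\|_{C^l(g_N)}\le C_l(1+|t|)^{-1}\quad\text{for all }l.\tag{1.1}$$
*Then there is a Ricci flow on $S^1\times N$ with a Type I singularity whose singularity models are, up to scaling, exactly the following flows on $\mathbb R\times N$:*
$$dy^2+(1-s)g_N\qquad\text{and}\qquad dy^2+h(s-T),\quad T\ge0.$$

No symmetry is assumed, and $h(0)$ may be far from Einstein. The Question remains open in dimension 4. We do not claim that our singularities are stable under perturbation.

### The idea

We start from an idea of Choi, Haslhofer and Hershkovits [CHH] for mean curvature flow. They blow up at centres $X_i$ converging to a cylindrical singular point, at the scale where the flow around $X_i$ ceases to look cylindrical. The limit has different shapes at two scales, so it is not self-similar. In [CHH] the change of shape is forced by a hypothetical sequence of spherical singularities.

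If the cross-section of the cylinder is unstable, the change of shape can be forced with no further singularities. We excite the unstable mode $\varphi$ on the fibre over $x\in S^1$ with amplitude $\rho(x)\approx\delta x^4$. The fibre over $0$ pinches self-similarly. The fibre over $x\neq0$ looks like the shrinker down to the scale $\rho(x)^{1/2}$, where it departs along a rescaled copy of $h$. Blowing up at $x_i\to0$ at this transition scale gives $\mathbb R\times h$.

The main work is to show that an exact Ricci flow behaves in this way. The quartic profile is modelled on the flat blow-up profiles of the semilinear heat equation [HV, BK]. We use standard linear parabolic theory (existence, local $L^p$ estimates and Schauder estimates) freely.

## 2. Ancient solutions, and the deduction of Theorem 1

Let $(N,g_N)$ be admissible and $\varphi\in\ker\Delta_L$. On an Einstein manifold, $\Delta_L$ commutes with trace and divergence. So $\operatorname{tr}\varphi$ and $\operatorname{div}\varphi$ are harmonic. Bochner's theorem and the formula for the linearized Ricci tensor then give
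$$\operatorname{tr}\varphi=:c\ \text{ is constant},\qquad\operatorname{div}\varphi=0,\qquad D\mathrm{Ric}_{g_N}(\varphi)=0.\tag{2.1}$$

For metrics $g,\hat g$, let $W(g,\hat g)^a=g^{ij}\big(\Gamma(g)-\Gamma(\hat g)\big)^a_{ij}$ be the DeTurck vector field. If $g=\hat g+u$, then by [Sh, Lemma 2.1]
$$-2\mathrm{Ric}(g)+L_{W}g=-2\mathrm{Ric}(\hat g)-\Delta_L^{\hat g}u+Q(u),\tag{2.2}$$
$$Q(u)=g^{-1}*u*\hat\nabla^2u+g^{-1}*g^{-1}*\hat\nabla u*\hat\nabla u+g^{-1}*u*u*\widehat{\mathrm{Rm}}.$$

The next lemma is a standard unstable manifold construction (compare [Kr, CL]). We include it to obtain the precise form (1.1).

**Lemma 3.** *For every $\varphi_0\in\ker\Delta_L$ and all large $T$, there is a Ricci flow satisfying (1.1) with $\varphi=\varphi_0+Tg_N$.*

*Proof.* Put $\tilde h=|t|(g_N+v)$ and $\tau=-\log|t|$. The Ricci–DeTurck flow with background $g_N$ becomes $\partial_\tau v=(1-\Delta_L)v+Q(v)$. We seek $v=e^\tau\varphi_0+v_1$ on $(-\infty,\tau_0]$, with
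$$v_1(\tau)=\int_{-\infty}^\tau e^{(\tau-\tau')(1-\Delta_L)}Q(v(\tau'))\,d\tau'.$$

The operator $e^{a(1-\Delta_L)}$ has norm at most $e^a$ on $L^2$. Together with local parabolic estimates, this shows that the integral operator maps sources of size $e^{2\tau}$ in $C^\alpha$ to solutions of size $Ce^{2\tau}$ in $C^{2,\alpha}$. Here norms are taken on unit time intervals, and $C$ is independent of $\tau_0$.

For $\tau_0\ll0$, the right side therefore preserves a large fixed ball in this weighted space, and has Lipschitz constant at most $Ce^{\tau_0}$ there. We obtain a fixed point. Interior estimates give $\|v_1\|_{C^l}\le C_l|t|^{-2}$ for all $l$.

By (2.1), the linearization of $W(\cdot,g_N)$ at $g_N$ annihilates $\varphi_0$. Hence $W(\tilde h,g_N)=|t|^{-1}W(g_N+v,g_N)$ has size $|t|^{-3}$ in each $C^l$. Integrating $-W$ from $t=-\infty$ gives diffeomorphisms $\Psi_t$ within $C_l|t|^{-2}$ of the identity in $C^l$. Then $\Psi_t^*\tilde h(t)$ is a Ricci flow within $C_l|t|^{-1}$ of $|t|g_N+\varphi_0$. Finally, replace $t$ by $t-T$. ∎

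Now let $g_N$ be Kähler–Einstein with $\mathrm{Ric}=\frac12g_N$. We recall two facts from [Koi] and [Be, Chapter 12]. The operator $\Delta_L$ preserves the splitting into $J$-invariant and $J$-anti-invariant tensors, and:

- on $J$-invariant tensors, it corresponds to the Hodge Laplacian on real $(1,1)$-forms;
- on anti-invariant tensors, $\nabla^*\nabla-2\mathrm{Rm}\ge0$, so that $\Delta_L\ge1$.

Hence $(N,g_N)$ is admissible, and $\ker\Delta_L\cong H^{1,1}(N;\mathbb R)$. The resulting instability when $h^{1,1}>1$ was observed in [CHI].

**Proof of Theorem 1, assuming Theorem 2.** Let $N$ be a smooth cubic surface. It is simply connected, has $b_2=h^{1,1}=7$, and carries a Kähler–Einstein metric $g_N$ [Ti]. It has no nonzero holomorphic vector fields, so $\mathrm{Isom}(g_N)$ is finite.

Choose a trace-free $\varphi_0\in\ker\Delta_L$ of unit $L^2$ norm, and let $h$ be given by Lemma 3. Take the product of the flow from Theorem 2 with a flat torus $T^{n-5}$. This flow is of Type I, and up to scaling it has $\mathbb R^{n-4}\times h$ as a singularity model.

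*No slice $h(t_*)$ is a soliton.* The scalar curvature of $h$ is positive for $t\ll0$, hence for all $t$. So a soliton $h(t_*)$ would be shrinking, as one sees by integrating the trace of the soliton equation. Two Ricci flows on a closed manifold that agree at one time agree at all earlier times [Kot]. Thus $h$ would be self-similar on $(-\infty,t_*]$.

The scale-invariant quantity $\mathrm{Vol}^{1/2}\max|\mathrm{Ric}-\frac R4h|$ would then be constant in $t$. By (1.1) it tends to $0$ as $t\to-\infty$. So $h(t_*)$ would be Einstein, and each earlier $h(t)$ would be a multiple of it. By (1.1), $\varphi$ would be a multiple of $g_N$. This contradicts $\varphi_0\ne0$.

*No slice of the model is a product of solitons.* A closed simply connected 4-manifold with a nontrivial de Rham splitting is diffeomorphic to $S^2\times S^2$. So $(N,h(t_*))$ is irreducible. By uniqueness of the de Rham decomposition, any product decomposition of $\mathbb R^{n-4}\times(N,h(t_*))$ has a factor $\mathbb R^j\times(N,h(t_*))$. Suppose this factor satisfies $\mathrm{Ric}+\frac12L_Vg=\lambda g$. Restricting to the totally geodesic slice $\{0\}\times N$ shows that $h(t_*)$ is a soliton, with vector field the tangential part of $V$. We have just excluded this.

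*The family.* Suppose the models built from $\varphi_0$ and $\varphi_0'$ agree up to isometry, scaling and time translation. The isometry preserves the compact factor. So $h(t)=\lambda\Psi^*h'(t/\lambda+a)$ for $t\ll0$, with a fixed diffeomorphism $\Psi$. By (1.1), $\Psi^*g_N=g_N$ and $\varphi_0=\lambda\Psi^*\varphi_0'$, which forces $\lambda=1$. Thus distinct points of $S^5/\mathrm{Isom}(g_N)$ give distinct models. ∎

The rest of the paper proves Theorem 2. Fix $N,g_N,\varphi,h$. Throughout, $\delta>0$ is small, and constants $C$ are independent of $\delta$.

## 3. An approximate solution

### Weights

For $x\in S^1=\mathbb R/2\pi\mathbb Z$ and $t\in[-1,0)$, put $\sigma=2|\sin(x/2)|$ and
$$\rho=\delta\sigma^4,\qquad r^2=|t|+\rho,\qquad\ell^2=|t|+\sigma^2,\qquad w=\frac{\delta\ell^4}{r^2},\qquad\varepsilon=\frac{\delta\ell^3}{r}.$$
Here $r$ will be the curvature scale, and $\ell$ is comparable to the parabolic distance to $(0,0)$. The weight $w$ bounds the deviation from the cylinder, and $\varepsilon$ bounds the variation in $x$. Directly from the definitions,
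$$r\le\ell\le\sqrt5,\qquad\frac\rho{r^2}\le w\le2,\qquad\delta\ell^2\le\varepsilon=\frac{wr}{\ell}=\ell(\delta w)^{1/2}\le w.\tag{3.1}$$

For a family $B(x,t)$ of tensors on $N$, we write $B=O(m)$ if
$$r^{i+2j}\,|\partial_x^i\partial_t^j\nabla^lB|_{g_N}\le C_{jl}\,m\qquad\text{for }i\le4\text{ and all }j,l,$$
where $\nabla$ is the connection of $g_N$. Since $|\partial_x^i\rho|\le C_i\delta\ell^{4-i}$, we have
$$\rho/r^2=O(w),\qquad\rho_x/r=O(\varepsilon),\qquad\rho_{xx}=O(\varepsilon).\tag{3.2}$$
In particular $|r_x|\le C\varepsilon\le C\delta^{1/2}$. Also $|\ell_x|\le1$, and every product $m$ of powers of $r,\ell,w$ satisfies $m=O(m)$.

### The ansatz

The function
$$P(x,t)=6-8e^{-t}\cos x+2e^{-4t}\cos2x$$
satisfies $P_t=P_{xx}$ and $P(x,0)=\sigma^4$. It vanishes to parabolic order four at $(0,0)$, so $|\partial_x^i\partial_t^jP|\le C_{ij}\ell^{4-i-2j}$. Using also $P-\sigma^4=t\int_0^1P_t(x,\theta t)\,d\theta$, we get
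$$\frac{\delta P_x}{r}=O(\varepsilon),\qquad\delta P_{xx}=O(\varepsilon),\qquad\frac{\delta(P-\sigma^4)}{r^2}=O(\delta\ell^2).\tag{3.3}$$

Define $H(a,t)=a\,h(t/a)$ for $a>0$, and $H(0,t)=|t|g_N$. For each $a\ge0$ this is a Ricci flow. We abbreviate
$$H=H(\rho(x),t)=|t|g_N+\rho\varphi+\Xi,\qquad\Xi=\rho\,\xi(t/\rho),$$
with $\Xi=0$ at $x=0$.

To estimate $\Xi$, put $v=(\varphi+\xi)/|t|$ for $t\le-1$. Then
$$\partial_t\xi=-2\big(\mathrm{Ric}(g_N+v)-\mathrm{Ric}(g_N)\big).$$
By (2.1), the right side is $-2D\mathrm{Ric}_{g_N}(\xi)/|t|$ plus terms at least quadratic in $v$. Induction on $j$ gives $\|\partial_t^j\xi\|_{C^l}\le C_{jl}(1+|t|)^{-1-j}$. Since $\partial_x=(\rho_x/\rho)\,\rho\partial_\rho$ on functions of $(\rho,t)$, it follows that
$$|\partial_x^i\partial_t^j\nabla^l\Xi|\le C_{ijl}\,\delta^2\sigma^{8-i}r^{-2-2j}.\tag{3.4}$$
So $\Xi$ is $C^7$ in $x$, and $\Xi/r^2=O(w^2)$.

To obtain a smooth metric, we cut $\Xi$ off near $x=0$. Let $\eta=\eta_0(\sigma^2/|t|)$, where $\eta_0$ is smooth, equals $0$ on $[0,1]$ and equals $1$ on $[2,\infty)$. Set
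$$k=|t|g_N+\delta P\varphi+\eta\Xi,\qquad\hat g=dx^2+k,\qquad Z=\zeta\partial_x,\quad\zeta=-\frac{c\,\delta P_x}{2r^2}.$$
Then $k=H+\kappa$, where $\kappa=\delta(P-\sigma^4)\varphi+(\eta-1)\Xi$.

On the support of $1-\eta$ we have $\ell^2\le3|t|\le3r^2$, and hence $w\le3\delta\ell^2\le3\varepsilon$. So (3.2)–(3.4) give
$$\begin{gathered}H/r^2=g_N+O(w),\qquad\kappa/r^2=O(\delta\ell^2),\qquad r\zeta=O(\varepsilon),\\ \kappa/r^2=\delta(P-\sigma^4)r^{-2}\varphi+O(w\varepsilon),\qquad\kappa_t=\delta P_t\varphi+O(w\varepsilon),\\ k_x/r=\delta P_xr^{-1}\varphi+O(w\varepsilon),\qquad k_{xx}=\delta P_{xx}\varphi+O(w\varepsilon).\end{gathered}\tag{3.5}$$

The metrics $H/r^2=h(t/\rho)/(1+|t|/\rho)$ are uniformly equivalent to $g_N$. For small $\delta$, so are the metrics $(H+\theta\kappa)/r^2$ with $0\le\theta\le1$.

On the support of $\eta$ we have $\sigma\ge\ell/\sqrt2$. Thus $\hat g$ is smooth, and the scaled derivatives of $k/r^2$ and $r\zeta$ of *all* orders are bounded.

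### The error

Split a symmetric 2-tensor $u$ on $S^1\times N$ into components $u_{00},u_{0N},u_{NN}$, where $0$ refers to $\partial_x$. Define its *normalization* to be
$$[u]=\big(u_{00},\ r^{-1}u_{0N},\ r^{-2}u_{NN}\big).$$
For each $(x,t)$, this is a section of $\mathbb E=\mathbb R\oplus T^*N\oplus S^2T^*N$. We equip $\mathbb E$ with the metric and connection induced by $g_N$.

**Lemma 4.** *Let $E=\partial_t\hat g+2\mathrm{Ric}(\hat g)-L_Z\hat g$ and $\mathcal E=r^2[E]$. Then*
$$\mathcal E=O(w\varepsilon)=O(\delta^{1/2}\ell w^{3/2}).$$

*Proof.* We have $L_Z\hat g=2\zeta_x\,dx^2+\zeta k_x$. The Ricci tensor of $dx^2+k$ is given by
$$\begin{aligned}2\mathrm{Ric}_{00}&=-\operatorname{tr}_kk_{xx}+\tfrac12|k_x|_k^2,\\ 2\mathrm{Ric}_{0N}&=\operatorname{div}_kk_x-d_N\operatorname{tr}_kk_x,\\ 2\mathrm{Ric}_{NN}&=2\mathrm{Ric}(k)-k_{xx}+k_xk^{-1}k_x-\tfrac12(\operatorname{tr}_kk_x)k_x.\end{aligned}$$
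The terms quadratic in $k_x$, and the term $\zeta k_x$, contribute $O(\varepsilon^2)$ to $\mathcal E$. This is acceptable, since $\varepsilon\le w$. Write $\gamma=k/r^2=g_N+O(w)$.

*The $00$ component.* By (3.5), $r^2\operatorname{tr}_kk_{xx}=\operatorname{tr}_\gamma k_{xx}=c\delta P_{xx}+O(w\varepsilon)$. Also $2r^2\zeta_x=-c\delta P_{xx}+O(\varepsilon^2)$. The leading terms cancel in $r^2E_{00}$.

*The $0N$ component.* We have $rE_{0N}=(\operatorname{div}_\gamma-d_N\operatorname{tr}_\gamma)(k_x/r)$. By (2.1), this operator maps $\varphi$ to $O(w)$. Now use (3.3) and (3.5).

*The $NN$ component.* Since $H_t=-2\mathrm{Ric}(H)$,
$$E_{NN}=(\kappa_t-k_{xx})+2\big(\mathrm{Ric}(k)-\mathrm{Ric}(H)\big)+O(\varepsilon^2).$$
The first bracket is $O(w\varepsilon)$, because $P_t=P_{xx}$. By scale invariance of the Ricci tensor, the second bracket equals
$$\int_0^1D\mathrm{Ric}_{\gamma_\theta}(\kappa/r^2)\,d\theta,\qquad\gamma_\theta=(H+\theta\kappa)/r^2=g_N+O(w).$$
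By (2.1), $D\mathrm{Ric}_{\gamma_\theta}(\varphi)=O(w)$. The coefficient of $\varphi$ in the expansion (3.5) of $\kappa/r^2$ is constant on $N$ and is $O(\varepsilon)$. So the integral is $O(w\varepsilon)$. ∎

## 4. The equation for the correction

We look for a solution $g=\hat g+u$ of
$$\partial_tg=-2\mathrm{Ric}(g)+L_{W(g,\hat g)+Z}\,g\qquad\text{on }S^1\times N\times[-1,0).\tag{4.1}$$
The initial value is not prescribed. Put $U=[u]$. By (2.2), equation (4.1) reads
$$\mathcal LU=-\mathcal E+\mathcal N(U),\tag{4.2}$$
where
$$\mathcal LU=r^2\big[\partial_tu+\Delta_L^{\hat g}u-L_Zu\big],\qquad\mathcal N(U)=r^2[Q(u)].$$

### Function spaces

For $z=(x_0,t_0)$ and $r_0=r(z)$, use the coordinates $y=(x-x_0)/r_0$ and $s=(t-t_0)/r_0^2$. Let
$$D_z=\{|y|\le1,\ -1\le s\le0,\ t\ge-1\}\times N.$$

On $D_z$ and on its parabolic double, each of $r,\ell,w$ is uniformly comparable to its value at $z$. For $r$ this follows from $|r_x|\le C\delta^{1/2}$. For $\ell$ it then follows from $|\ell_x|\le1$ and $r\le\ell$. If the double meets $\{t=-1\}$, then $r$, $\ell$ and $w/\delta$ are comparable to $1$ on it.

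Fix $\alpha\in(0,1)$. Using parabolic Hölder norms in these coordinates, define Banach spaces $X$ and $Y$ by the norms
$$\|U\|_X=\sup_z\frac{\|U\|_{C^{2,\alpha}(D_z)}}{(\ell w)(z)},\qquad\|F\|_Y=\sup_z\frac{\|F\|_{C^{\alpha}(D_z)}}{(\ell w^{3/2})(z)}.$$
Note that $(\ell w)^2\le C\ell w^{3/2}$. So Lemma 4 and the form of $Q$ give
$$\|\mathcal E\|_Y\le C\delta^{1/2},\qquad\|\mathcal N(U)-\mathcal N(U')\|_Y\le C(\|U\|_X+\|U'\|_X)\|U-U'\|_X\tag{4.3}$$
for $U,U'$ in a small ball of $X$ whose radius is independent of $\delta$.

### The model operator

On sections of $\mathbb E$, let
$$A=(\nabla^*\nabla+1)\oplus(\nabla^*\nabla+1)\oplus\Delta_L.$$
This operator is elliptic and self-adjoint, and $A\ge0$ by admissibility. Put
$$\mathcal L_0=r^2(\partial_t-\partial_x^2)+A-1.$$

For the exact cylinder $dx^2+|t|g_N$, with $r^2=|t|$ and $Z=0$, we have $\mathcal L=\mathcal L_0$. Indeed, differentiating the normalization in time contributes $0,-\frac12,-1$ on the three components. The Lichnerowicz Laplacian contributes $-r^2\partial_x^2$ plus $\nabla^*\nabla$, $\nabla^*\nabla+\frac12$ and $\Delta_L$, respectively.

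In general, (3.2) and (3.5) show that on $D_z$
$$r^2/r_0^2=1-s+O(w),\qquad r_0^{-2}\hat g=dy^2+(1-s)g_N+O(w),\qquad r_0\zeta=O(w).$$
So the coefficients of both $\mathcal L$ and $\mathcal L_0$ are within $Cw(z)$, in $C^\alpha(D_z)$, of those of $(1-s)(\partial_s-\partial_y^2)+A-1$. Therefore
$$\|(\mathcal L-\mathcal L_0)U\|_{C^\alpha(D_z)}\le Cw(z)\|U\|_{C^{2,\alpha}(D_z)}.\tag{4.4}$$

## 5. A right inverse

We construct a right inverse of $\mathcal L$ with a bound independent of $\delta$. The freedom in the initial value is used in the following scalar lemma.

**Lemma 5.** *Fix $\mu\ge0$. Let $f$ be locally Hölder continuous on $S^1\times[-1,0)$, with $|f|\le\ell w^{3/2}r^{-2\mu}$. Then there is a solution $b$ of $b_t-b_{xx}=f$, depending linearly on $f$, such that*
$$|b|\le C_\mu\,\ell w\,r^{2-2\mu},\qquad\|b(\cdot,-1)\|_{C^3}\le C_\mu\delta.$$

*Proof.* The hypothesis reads $|f|\le\delta^{3/2}\ell^7r^{-2\mu-3}$, and we want $|b|\le C\delta\ell^5r^{-2\mu}$. Put
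$$q=5-2\mu,\qquad J=\max(\lfloor q\rfloor,-1).$$
Then $q<J+1$. Since $r\le\ell$, terms bounded by $C\delta\ell^q$ are acceptable.

For $\tau\in[-1,0)$, let $v_\tau(x,t)$, $\tau<t\le0$, solve the heat equation with value $f(\cdot,\tau)$ at time $\tau$. Put $v_\tau=0$ for $t\le\tau$.

The functions $r(\cdot,\tau)$ and $\ell(\cdot,\tau)$ are 1-Lipschitz and at least $|\tau|^{1/2}$. So their values at two points $x,x'$ differ by a factor of at most $1+|x-x'|/|\tau|^{1/2}$. Lift to $\mathbb R$ and integrate against the Gaussian kernel. Since $t-\tau\le|\tau|$, we get
$$|\partial_x^jv_\tau(x,t)|\le C_j(t-\tau)^{-j/2}\,\delta^{3/2}\,\ell(x,\tau)^7\,r(x,\tau)^{-2\mu-3}.\tag{5.1}$$
In particular, if $\ell(x,t)^2\le|\tau|/2$, then
$$|\partial_x^jv_\tau(x,t)|\le C_j\delta|\tau|^{(q-j-1)/2}\le C_j\delta|\tau|^{(q-j)/2-1}.\tag{5.2}$$

For $0\le j\le J$, choose a solution $p_j$ of the heat equation that is a trigonometric polynomial in $x$ and satisfies, for $0\le i\le J$,
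$$\partial_x^ip_j(0,0)=\begin{cases}1&i=j,\\0&i\ne j.\end{cases}$$
This is possible because Vandermonde matrices are invertible. Taylor's theorem gives $|p_j|\le C\ell^j$. Define
$$\Theta_\tau=\sum_{j=0}^J\partial_x^jv_\tau(0,0)\,p_j,\qquad b=\int_{-1}^0(v_\tau-\Theta_\tau)\,d\tau.$$
The sum is empty if $J=-1$. Each $j$ in the sum satisfies $j\le q$. So by the first bound in (5.2), the coefficients of $\Theta_\tau$ have $L^1(d\tau)$ norm at most $C\delta$. Hence $b$ solves the equation and has the stated bound at $t=-1$.

Now fix $(x,t)$, write $\ell=\ell(x,t)$ and $r=r(x,t)$, and split the integral into two ranges.

*The range $|\tau|\ge2\ell^2$.* The function $v_\tau-\Theta_\tau$ solves the heat equation, and its derivatives of parabolic order at most $J$ vanish at $(0,0)$. In the region where (5.2) applies, its derivatives of parabolic order $j\in\{J+1,J+2\}$ are bounded by $C\delta|\tau|^{(q-j)/2-1}$. Taylor's theorem gives
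$$|v_\tau-\Theta_\tau|(x,t)\le C\delta\,\ell^{J+1}|\tau|^{(q-J-1)/2-1}.$$
Since $q<J+1$, the integral over this range is at most $C\delta\ell^q$.

*The range $|\tau|\le2\ell^2$.* By the first bound in (5.2), the integral of $|\Theta_\tau|$ is at most $C\delta\sum_j\ell^j\ell^{q-j+1}\le C\delta\ell^q$. In this range $\ell(x,\tau)^2\le3\ell^2$. So by (5.1), the integral of $|v_\tau|$ is at most
$$C\delta^{3/2}\ell^7\int_{|t|}^\infty(a+\rho(x))^{-\mu-3/2}\,da\le C\delta^{3/2}\ell^7r^{-2\mu-1}=Cw^{1/2}\,\delta\ell^5r^{-2\mu}.$$
As $w\le2$, the lemma follows. ∎

**Lemma 6.** *There is a linear map $\mathcal S_0:Y\to X$ with $\|\mathcal S_0\|\le C$ and*
$$\|\mathcal L_0\mathcal S_0F-F\|_Y\le C\delta^{1/2}\|F\|_Y.$$

*Proof.* Let $\|F\|_Y=1$. Since $\ell w=O(\ell w)$, there is a constant $C_0$, independent of $\delta$, with
$$|r^2(\partial_t-\partial_x^2)(\ell w)|\le C_0\,\ell w.$$
Let $\psi_1,\dots,\psi_I$ be an $L^2$-orthonormal basis of the eigensections of $A$ with eigenvalues $\mu_i\le C_0+2$. Write
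$$F=\sum_if_i(x,t)\psi_i+F^\perp,$$
with $F^\perp$ orthogonal to every $\psi_i$. Each summand has $Y$-norm at most $C$.

*High modes.* Solve $\mathcal L_0U^\perp=F^\perp$ with $U^\perp=0$ at $t=-1$. The operator $\mathcal L_0$ commutes with the spectral projections of $A$, so $U^\perp$ stays orthogonal to the $\psi_i$. Where it is positive, the function $m(x,t)=\|U^\perp(x,\cdot,t)\|_{L^2(N)}$ therefore satisfies
$$r^2(\partial_t-\partial_x^2)m+(C_0+1)m\le\|F^\perp\|_{L^2(N)}\le C\ell w.$$
The operator on the left, applied to $\ell w$, gives at least $\ell w$. So the maximum principle yields $m\le C\ell w$. Local $L^p$ and Schauder estimates on the doubles of the $D_z$ then give $\|U^\perp\|_X\le C$.

*Low modes.* Apply Lemma 5 with $\mu=\mu_i$ to the source $r^{-2\mu_i}f_i$. Call the solution $b_i$, and put $U_i=r^{2\mu_i-2}b_i\psi_i$. Schauder estimates give $\|U_i\|_X\le C$. Because $\partial_t(r^2)=-1$,
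$$\mathcal L_0U_i-f_i\psi_i=-r^2\Big(2(r^{2\mu_i-2})_x\,\partial_xb_i+(r^{2\mu_i-2})_{xx}\,b_i\Big)\psi_i.$$
By (3.2) and (3.1), the $C^\alpha(D_z)$ norm of the right side is at most $C\varepsilon\,\ell w\le C\delta^{1/2}\ell w^{3/2}$.

Set $\mathcal S_0F=U^\perp+\sum_iU_i$. ∎

Where $w$ is not small, $\mathcal L$ is not close to $\mathcal L_0$. But each fibre spends only a bounded time in that region, measured at its own scale. So there we can solve forward in time.

**Proposition 7.** *For small $\delta$ there is a linear map $\mathcal S:Y\to X$ with $\mathcal L\mathcal S=\mathrm{Id}$ and $\|\mathcal S\|\le C$.*

*Proof.* Let $w_0\in(0,1)$, to be chosen below. Constants $C'$ may depend on $w_0$, constants $C$ do not, and neither depends on $\delta$. We take $\delta$ small in terms of $w_0$. Let $\|F\|_Y=1$.

*Step 1: the cylindrical region.* Let $\chi=1-\eta_0(w/w_0)$. Then $\chi=O(1)$, uniformly in $w_0$. With $U_0=\mathcal S_0F$, we have $\mathcal L(\chi U_0)=F-F_1+R_1$, where
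$$F_1=(1-\chi)F-[\mathcal L,\chi]U_0,\qquad R_1=\chi(\mathcal L_0U_0-F)+\chi(\mathcal L-\mathcal L_0)U_0.$$
On the support of $\chi$ we have $w\le2w_0$. So Lemma 6 and (4.4) give
$$\|R_1\|_Y\le C(\delta^{1/2}+w_0^{1/2}).$$

The term $F_1$ is supported in $\{w\ge w_0\}$, and hence $\|F_1\|_Y\le C'$. On this set, $w_0|t|\le\delta\ell^4\le2\rho+2\delta|t|$. So if $\delta\le w_0/4$, then
$$|t|\le4\rho/w_0\qquad\text{on }\operatorname{supp}F_1.\tag{5.3}$$

*Step 2: the transition region.* Take a dyadic partition of unity $\beta_j=\beta(2^j\sigma)$, $j\ge-1$, on $S^1\setminus\{0\}$, with $\operatorname{supp}\beta\subset[\frac12,2]$. Let $\tilde\beta_j=\tilde\beta(2^j\sigma)$, where $\tilde\beta=1$ on $[\frac12,2]$ and $\operatorname{supp}\tilde\beta\subset[\frac14,4]$. Put
$$r_j=\delta^{1/2}4^{-j},\qquad\tau_j=128\,r_j^2/w_0,\qquad\Omega_j=\{\tfrac18<2^j\sigma<8\}\times N\times[-\tau_j,0).$$
For small $\delta$ we have $\tau_j\le4^{-j}/8\le\frac12$. On $\Omega_j$, the quantities $r/r_j$, $2^j\ell$ and $w$ all lie between $1/C'$ and $C'$. By (5.3), $\beta_jF_1$ vanishes for $t\le-\tau_j/2$.

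Solve $\mathcal LV_j=\beta_jF_1$ on each component of $\Omega_j$, with zero initial and boundary values. After parabolic rescaling by $r_j$, this is a uniformly parabolic system with scalar principal part. Its coefficients are bounded in $C^\alpha$ by $C'$, and the time interval has length $128/w_0$.

The maximum principle applied to $|V_j|^2$ gives $|V_j|\le C'2^{-j}$. Interior Schauder estimates give the same bound for the rescaled $C^{2,\alpha}$ norm near $\operatorname{supp}\tilde\beta_j$. Also $V_j=0$ for $t\le-\tau_j/2$, so $\tilde\beta_jV_j$ extends by zero.

The sum $V=\sum_j\tilde\beta_jV_j$ has bounded overlap. Thus $\|V\|_X\le C'$, and
$$\mathcal LV=F_1+\sum_j[\mathcal L,\tilde\beta_j]V_j.$$
The rescaled derivatives of $\tilde\beta_j$ are at most $Cr_j2^j\le C\delta^{1/2}$. So the last sum has $Y$-norm at most $C'\delta^{1/2}$.

*Step 3: conclusion.* The linear map $\mathcal S_1F=\chi U_0+V$ satisfies $\|\mathcal S_1\|\le C'$ and $\mathcal L\mathcal S_1=\mathrm{Id}+\mathcal R$, where
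$$\|\mathcal R\|_{Y\to Y}\le Cw_0^{1/2}+C'\delta^{1/2}.$$
Fix $w_0$ so that the first term is at most $\frac14$. For all small $\delta$, the second term is also at most $\frac14$. Then $\mathcal S=\mathcal S_1(\mathrm{Id}+\mathcal R)^{-1}$ is the required map. ∎

## 6. Proof of Theorem 2

### Existence and the Type I bound

Consider the map
$$U\mapsto\mathcal S\big(-\mathcal E+\mathcal N(U)\big).$$
By (4.3) and Proposition 7, for small $\delta$ it is a contraction of a ball of radius $C\delta^{1/2}$ in $X$. Fix such a $\delta$. The fixed point solves (4.2). It gives a solution $g=\hat g+u$ of (4.1) by Riemannian metrics, with
$$\|U\|_{C^{2,\alpha}(D_z)}\le C\delta^{1/2}(\ell w)(z)\le C\delta^{1/2}\ell(z).\tag{6.1}$$

Equation (4.1) is strictly parabolic, and $\hat g$ and $Z$ have bounded scaled derivatives of all orders. So $g$ is smooth for $t>-1$, and all its scaled derivatives are bounded for $t\ge-\frac12$.

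Let $\Phi_t$ be the flow of $-(W(g,\hat g)+Z)$ with $\Phi_{-1/2}=\mathrm{id}$. Then $G(t)=\Phi_t^*g(t)$, $t\in[-\frac12,0)$, is a smooth Ricci flow on $S^1\times N$. Moreover
$$|\mathrm{Rm}_{g}|\le Cr^{-2}\le C/|t|,\tag{6.2}$$
which is the Type I bound.

### Blow-up at the scale $r$

Let $(p_i,t_i)$ be any sequence of points of the flow $G$. Let $x_i$ be the $S^1$-coordinate of $\Phi_{t_i}(p_i)$, and suppose that $r_i:=r(x_i,t_i)\to0$. Equivalently, $(x_i,t_i)\to(0,0)$. After passing to a subsequence, the $N$-coordinates of $\Phi_{t_i}(p_i)$ converge, and
$$\rho(x_i)/r_i^2\to a\in[0,1],\qquad t_i/r_i^2\to a-1.$$

Use the coordinates $y=(x-x_i)/r_i$ and $s=(t-t_i)/r_i^2$. On compact subsets of $\{(y,s):s\le0\}$ we have $\ell\to0$, and so $|r_x|\le C\varepsilon\le C\ell\to0$. Hence $\rho/r_i^2\to a$ and $r^2/r_i^2\to1-s$ on these sets. By homogeneity and continuity of $H$,
$$r_i^{-2}H(\rho,t)=H(\rho/r_i^2,\,t/r_i^2)\to H(a,\,a-1+s).$$
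By (3.5) and (6.1), the quantities $\kappa/r^2$, $r\zeta$ and $U$ tend to zero. Therefore
$$r_i^{-2}g(t_i+r_i^2s)\longrightarrow dy^2+H(a,\,a-1+s).\tag{6.3}$$
The uniform derivative bounds make all these convergences locally smooth.

In particular, the rescaled vector field $r_i^2(W+Z)$ tends to zero locally smoothly. So $\Phi_t\circ\Phi_{t_i}^{-1}$ tends to the identity in these coordinates. It follows that the pointed Ricci flows $(r_i^{-2}G(t_i+r_i^2s),\,p_i)$ converge smoothly to the right side of (6.3).

### The list of models

If $a=0$, the limit is the cylinder $dy^2+(1-s)g_N$. If $a>0$, it is a parabolic rescaling of $dy^2+h(s-T)$, with $T=(1-a)/a$.

All these flows have positive scalar curvature. For $h$, this holds for $t\ll0$ by (1.1), and it is preserved by the flow. So $r_i^2|\mathrm{Rm}|(p_i,t_i)$ has a positive limit. Thus $G$ is singular at time $0$, and normalizing by curvature instead of by $r_i^{-2}$ only rescales the limit.

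By (6.2), every sequence with $|\mathrm{Rm}|(p_i,t_i)\to\infty$ has $r_i\to0$. So every singularity model is on the list in Theorem 2.

Conversely, every $a\in[0,1]$ is attained by some sequence $(x_i,t_i)\to(0,0)$. In particular, choose $x_i\to0$ with $x_i\neq0$ and $|t_i|/\rho(x_i)\to0$. Then $a=1$, and the blow-up at the transition scale $\rho(x_i)^{1/2}$ is exactly $dy^2+h(s)$. This proves Theorem 2, and with it Theorem 1. ∎

## References

[AIK] S. Angenent, J. Isenberg, D. Knopf, *Degenerate neckpinches in Ricci flow*, J. Reine Angew. Math. 709 (2015).

[Ba] R. Bamler, *Structure theory of non-collapsed limits of Ricci flows*, arXiv:2009.03243.

[Be] A. Besse, *Einstein Manifolds*, Springer, 1987.

[Br] S. Brendle, *Ancient solutions to the Ricci flow in dimension 3*, Acta Math. 225 (2020).

[BK] J. Bricmont, A. Kupiainen, *Universality in blow-up for nonlinear heat equations*, Nonlinearity 7 (1994).

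[CFSZ] B. Chow, M. Freedman, H. Shin, Y. Zhang, *Curvature growth of some 4-dimensional gradient Ricci soliton singularity models*, arXiv:1903.09181.

[CH] B. Choi, R. Haslhofer, *A note on blowup limits in 3d Ricci flow*, arXiv:2109.13875.

[CHH] B. Choi, R. Haslhofer, O. Hershkovits, *A note on the selfsimilarity of limit flows*, arXiv:1910.02341.

[CHI] H.-D. Cao, R. Hamilton, T. Ilmanen, *Gaussian densities and stability for some Ricci solitons*, arXiv:math/0404165.

[CL] K. Choi, Y. Lai, *Convergence of Ricci flow and long-time existence of harmonic map heat flow*, arXiv:2504.02804.

[DDSZ] P. Daskalopoulos, W. Du, N. Šešum, Z. Zhao, *Unique asymptotics of $SO(k)\times SO(n-k+1)$ symmetric ancient ovals of Ricci flow*, arXiv:2607.03383.

[EMT] J. Enders, R. Müller, P. Topping, *On Type-I singularities in Ricci flow*, Comm. Anal. Geom. 19 (2011).

[GIK] C. Guenther, J. Isenberg, D. Knopf, *Linear stability of homogeneous Ricci solitons*, arXiv:math/0606793.

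[HV] M. Herrero, J. Velázquez, *Flat blow-up in one-dimensional semilinear heat equations*, Differential Integral Equations 5 (1992).

[JS] W. Jian, J. Song, *Finite-time singularities of the Kähler–Ricci flow on Fano bundles II*, arXiv:2609.20513.

[Koi] N. Koiso, *Einstein metrics and complex structures*, Invent. Math. 73 (1983).

[Kot] B. Kotschwar, *Backwards uniqueness for the Ricci flow*, Int. Math. Res. Not. (2010).

[Kr] K. Kröncke, *Stability and instability of Ricci solitons*, Calc. Var. Partial Differential Equations 53 (2015).

[Na] A. Naber, *Noncompact shrinking four solitons with nonnegative curvature*, J. Reine Angew. Math. 645 (2010).

[Sh] W.-X. Shi, *Deforming the metric on complete Riemannian manifolds*, J. Differential Geom. 30 (1989).

[St] M. Stolarski, *Closed Ricci flows with singularities modeled on asymptotically conical shrinkers*, arXiv:2202.03386.

[Ti] G. Tian, *On Calabi's conjecture for complex surfaces with positive first Chern class*, Invent. Math. 101 (1990).
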